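# Smooth Nielsen realization for K3 surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Farb and Looijenga attached a lattice $\mathbf L_G$ to each finite group $G$ of isometries of the K3 lattice. They showed that $G$ comes from isometries of a Ricci-flat metric exactly when $\mathbf L_G$ has no $(-2)$-vector, and that for $|G|=2$ the same condition decides whether $G$ comes from a group of diffeomorphisms. We prove the smooth criterion for every $G$ that acts on a positive $3$-plane through a cyclic, dihedral or tetrahedral group. In particular the smooth and complex realization problems have the same answer for all cyclic groups and all groups of odd order. The actions of "Coxeter type", which Farb and Looijenga suspected not to exist, do not occur on the K3 manifold, but they do occur on exotic copies of it. The main tool is a set of relations among equivariant Seiberg–Witten invariants, obtained from $U(N)$ monopoles with $N$ spinors.

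## 1. Introduction

Let $M$ be the smooth $4$-manifold underlying a K3 surface, let $\Lambda=H^2(M;\mathbb Z)$, and let $O^+(\Lambda)$ be the image of $\mathrm{Diff}(M)$ in the orthogonal group of $\Lambda$. A *root* is a vector of square $-2$. One can ask whether a finite subgroup $G\subset O^+(\Lambda)$ lifts to diffeomorphisms, to isometries of a Ricci-flat metric, or to automorphisms of a complex structure. Farb and Looijenga [FL] answered the last two questions, and the first for groups of order two. This paper concerns the first.

### 1.1. The realization theorem

A finite group $G$ acting on $\Lambda$ through $O^+(\Lambda)$ preserves a positive definite $3$-plane $P\subset\Lambda_{\mathbb R}$. We call its image $\bar G\subset SO(P)$ the *rotation group* of $G$, and say that $G$ is *symplectic* if $\bar G=1$. Following [FL], $\mathbf L_G\subset \Lambda$ is the sublattice orthogonal to all irreducible subrepresentations of $\Lambda_{\mathbb R}$ of a type occurring in $P$. It is negative definite.

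**Theorem 1.1 (Smooth Nielsen realization).** *Let $G\subset O^+(\Lambda)$ be a finite group whose rotation group is neither octahedral nor icosahedral. The following are equivalent.*

1. *$G$ lifts to $\mathrm{Diff}(M)$.*
2. *$G$ lifts to the isometry group of a Ricci-flat metric on $M$.*
3. *$\mathbf L_G$ contains no root.*

The equivalence of (2) and (3) is [FL, Theorem 1.2], so the new assertion is that (1) implies (3). The hypothesis holds for all symplectic groups, all nilpotent groups and all groups of odd order. By the same theorem of [FL], the criterion also applies to finite groups of mapping classes that preserve a component of Teichmüller space, and we get the following.

**Corollary 1.2 (Smooth equals complex).** *Suppose a finite group $G\subset O^+(\Lambda)$ fixes a vector of positive square, as it does if it is cyclic or of odd order. Then $G$ lifts to $\mathrm{Diff}(M)$ if and only if it lifts to the automorphism group of a complex structure on $M$.*

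### 1.2. Groups of prime order

Under hypotheses on the action, [FL, §4.1] divides symplectic groups of diffeomorphisms of odd prime order into *Nikulin type*, where $\mathbf L_G$ has no root, and *Coxeter type*, where it is spanned by roots. No hypothesis is needed to exclude the second type.

**Theorem 1.3 (No Coxeter type).** *Let $G\subset\mathrm{Diff}(M)$ be symplectic of odd prime order $p$. Then $p\in\{3,5,7\}$, the fixed set consists of $24/(p+1)$ points at which $G$ acts through $SU(2)$, and $\mathbf L_G$ contains no root.*

In particular such a $G$ is not homologically trivial. The absence of roots depends on the smooth structure.

**Theorem 1.4 (Coxeter type on exotic K3 manifolds).** *For $p=3,5,7$ there is a smooth manifold homeomorphic to $M$ with a smooth symplectic action of a group $G$ of order $p$ for which $\mathbf L_G$ contains roots.*

### 1.3. Concluding remarks

We do not settle the two remaining rotation groups.

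**Question 1.5.** Does Theorem 1.1 hold when $\bar G$ is octahedral or icosahedral?

**Methods.** On a Kähler K3 surface a root of type $(1,1)$ is effective up to sign, and effective classes cannot sum to zero. We need a substitute for this in gauge theory. It comes from a smooth analogue of the Quot schemes of [OP, Li], whose torus fixed loci involve products of Seiberg–Witten moduli spaces. Localization on Quot schemes is used to produce relations in [MOP].

The idea of localizing on non-abelian monopole spaces is due to Pidstrigach–Tyurin and Okonek–Teleman; see [FeL, Ze]. Large perturbations by closed forms go back to Taubes [Ta]. With several spinors the moduli space is in general not compact. We show that a large harmonic perturbation splits off a compact part, and that low-degree integrals over this part can be localized without gluing theory.

**Relation to other work.** Obstructions for involutions are due to Bryan [Br], Baraglia–Konno [BK1], Farb–Looijenga and Konno [Ko]. In odd order, Liu–Nakamura [LN] exclude one type of $\mathbb Z/3$-action, Chen–Kwasik [CK] treat actions preserving a symplectic form, and Baraglia [Ba3] restricts actions preserving an almost complex structure with $c_1=0$. We use Baraglia's equivariant Seiberg–Witten theory [Ba2] throughout, and §6.1 adapts the Euler class argument of [Ba1].

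## 2. A localization formula for $U(N)$ monopoles

In this section $X$ is a closed, simply connected, almost complex $4$-manifold with a metric and a spin$^c$ structure with spinor bundles $S^\pm$. We write $\operatorname{ind}(y)$ for the index of the Dirac operator coupled to $y$, equivariantly or in families as required. Cohomology has coefficients in $\mathbb F_\ell$ with $\ell$ prime.

### 2.1. The equations

Let $W,E$ be hermitian bundles of rank $N$, with a fixed connection on $W$. Let $\Omega$ be either one harmonic self-dual form of norm one or the sphere of all such forms. We regard these as trace-free hermitian endomorphisms of $S^+$. For $\omega\in\Omega$, a connection $A$ on $E$ and a section $\psi$ of $S^+\otimes\mathrm{Hom}(W,E)$, consider
$$D_A\psi=0,\qquad F_A^+=\mu(\psi)-r\,\omega\otimes 1_E. \tag{2.1}$$
Here $\mu(\psi)$ is the part of $\psi\psi^*\in\mathrm{End}(S^+\otimes E)$ that is trace-free on $S^+$. Call $\psi$ *full* if at some point some component $W_x\to E_x$ of $\psi$ is invertible.

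**Lemma 2.1 (A gap).** *Take $K$ large, and then $r$ large depending on $c_1(E)$ but not on $c_2(E)$. Every solution with $\|\psi\|_{L^2}^2\le Kr$ is full and satisfies $\|\psi\|_{L^2}^2<Kr$ and $\|F_A^+\|_{L^2}^2=O(r)$.*

*Proof.* The Weitzenböck formula contains the term
$$\langle F_A^+,\mu(\psi)\rangle=|F_A^+|^2+r\langle F_A^+,\omega\otimes1\rangle.$$
Since $\omega$ is closed, the last summand integrates to a fixed multiple of $r\,c_1(E)\cdot[\omega]$. Hence $\|\nabla_A\psi\|^2+\|F_A^+\|^2=O(r)$, and so $\|\psi\|_{L^4}^2=O(r)$.

At a point write $\omega=\mathrm{diag}(z,-z)$ and $\psi=(a,b)$. Call the point good if $z>0$ and $|F_A^+|\le rz/2$ in operator norm. There (2.1) gives $rz\le aa^*-bb^*\le3rz$ and $|ab^*|\le rz/2$. So $a$ is invertible, $|b|^2\le rz/4$ and $|a|^2\le 4rz$.

The zero set of $\omega$ has measure zero, so the volume $v$ of the set of bad points tends to zero as $r\to\infty$. Thus $\|\psi\|^2\le Cr+v^{1/2}O(r)$ with $C$ independent of $K$. ∎

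We also take $K$ so large that the usual a priori bound places every direct sum of rank one solutions in the range of the lemma.

For $k\ge0$ let $\mathcal B_k$ be the space of gauge classes of pairs $(A,\psi)$, with $\psi$ full and $\|\psi\|^2<Kr$, on the bundle with Chern classes $c_1(E)$ and $c_2(E)-k$. The gauge group acts freely, so there is a universal bundle $\mathbb E$.

The virtual tangent bundle $T$ is $\operatorname{ind}(W^*\otimes\mathbb E)$ minus a real bundle with complexification $\operatorname{ind}(\bar S^+\otimes\mathrm{End}\,\mathbb E)$. The almost complex structure orients $T$. If $d$ is the expected dimension in $\Omega\times\mathcal B_0$, then the expected dimension in $\Omega\times\mathcal B_k$ is $d-2Nk$.

### 2.2. The formula

Suppose a finite group acts on $X,S^\pm,W$, preserving metrics and connections and fixing $\Omega$ pointwise. Suppose that modulo scalars on $W$ it is an elementary abelian $\ell$-group $\Gamma$. Then $\Gamma$ acts on each $\mathcal B_k$.

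We call the action *split* if the elements acting trivially on $X$ decompose $W$ into line bundles with distinct characters. By fullness, a fixed configuration is then a sum of rank one configurations. The fixed solutions in a component of $\Omega\times\mathcal B_k^\Gamma$ therefore form a compact set $F$, with a virtual class $[F]$ in the homology of that component.

**Theorem 2.2 (Localization).** *To each $\alpha\in H^{2j}_\Gamma(\mathcal B_0)$ with $j<N$ one can assign $I(\alpha)\in H^*(B\Gamma)$ with the following properties.*

1. *It is compatible with restriction to subgroups and independent of the invariant connection on $W$.*
2. *If the action is split and $[F]=0$ whenever $k>0$, then, summing over the $F$ with $k=0$,*
$$I(\alpha)=\sum_F\int_{[F]}\frac{\alpha}{e(T^{\rm mov})}.$$

*Proof.* *Step 1: perturbations.* Given sections $f_1,\dots,f_n$ of $(S^+)^*\otimes W$, put $\phi_i=(\nabla_A^*\nabla_A+1)^{-1}(\psi f_i)$, a section of $E$. A *perturbation* adds to (2.1) a smooth, compactly supported, gauge equivariant function of the pointwise values of $\psi,\phi_1,\dots,\phi_n$. It may also change the connection on $W$.

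For a compact family of smooth configurations we can choose the $f_i$ so that the $\phi_i$ span every fibre of $E$. Otherwise a Green's function of $\nabla_A^*\nabla_A+1$ would vanish on the open set where $\psi$ is full, contradicting unique continuation. So perturbations can take arbitrary prescribed smooth values, depending smoothly on parameters.

Consider complex representations $V$ of $\Gamma$ that parametrize a smooth equivariant family of perturbations vanishing at $0$. They form a directed system under direct sum. Let $\mathcal N_{V,k}\subset V\times\Omega\times\mathcal B_k$ be the solution space. Any compact subset of it becomes regular when $V$ is enlarged.

Let the parameter stay bounded. Where $|\psi|$ is large, the Weitzenböck formula gives $\Delta|\psi|^2\le C|\psi|^2$. Hence $\psi$, the $\phi_i$ and $F_A^+$ are bounded in $L^\infty$, and the energy is bounded. The system for $(A,\psi,\phi_i)$ is local and elliptic. Uhlenbeck compactness and removal of singularities therefore apply as in [DK, §4.4] and [FeL], and $\psi$ converges in $L^2$.

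Forgetting the positions of the bubbles gives a locally compact Hausdorff space $\mathcal N_V=\bigcup_k\mathcal N_{V,k}$, in which each union $\bigcup_{k\ge k_0}\mathcal N_{V,k}$ is closed. By Lemma 2.1 the projection $\mathcal N_V\to V$ has compact zero set. So the Thom class of $V$ pulls back to a class $\tau_V\in H^*_{\Gamma,c}(\mathcal N_V)$ in compactly supported Čech cohomology.

*Step 2: the integral.* Let $\tilde Y/\Gamma$ be a closed oriented manifold of dimension $y$ approximating $B\Gamma$. For $Z_V\subset\mathcal N_V$ a locally closed union of strata put
$$\mathbb H^i(Z)=\varinjlim_V H_c^{i+\dim_{\mathbb R} V}(Z_V\times_\Gamma\tilde Y).$$
The transition maps are given by multiplication with Thom classes, and they commute with the long exact sequences.

Every class on one stratum is eventually supported in its regular locus. Thus $\mathbb H^i$ of the $k$-th stratum vanishes for $i>d+y-2Nk$. It follows that for $i\ge d+y-2N+2$ every element of $\mathbb H^i(\mathcal N)$ comes from a unique element on the stratum $k=0$. There it can be multiplied by $\alpha$ and integrated.

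Using Poincaré duality on $\tilde Y/\Gamma$ and letting $\tilde Y$ grow, we get an $H^*(B\Gamma)$-linear map $H^*_{\Gamma,c}(\mathcal N_V)\to H^*(B\Gamma)$. It is ordinary integration against $\alpha$ on classes supported in the regular locus of $\mathcal N_{V,0}$. Let $I(\alpha)$ be its value on $\tau_V$. Naturality is clear. Lemma 2.1 holds uniformly along a path of connections on $W$, so such a path gives a homotopy of $\tau_V$. This proves (1).

*Step 3: null-homologies.* We claim that a cycle in the regular locus of $\mathcal N_{V,k}^\Gamma$ that bounds in $\Omega\times\mathcal B_k^\Gamma$ bounds in the regular locus for a larger $V$.

Choose compact domains $Z_0\subset Z\subset\mathbb R^n$ and a smooth family of smooth fixed configurations over $Z$. We arrange that they solve the equations with a parameter $v(z)\in V^\Gamma$ for $z\in Z_0$, and that the cycle comes from $Z_0$ and dies in $Z$. Extend $v$ over $Z$. By Step 1 and averaging, there are invariant perturbations $\Theta_z$ that cancel the error at each $z\in Z$.

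Adjoin the family $(s,z)\mapsto s\Theta_z$ to $V$. At $s=1$ all of $Z$ consists of solutions, and over $Z_0$ we have solutions for all $s$. So the cycle now bounds. A further enlargement makes the chain regular, which proves the claim.

*Step 4: localization.* Fixed solutions are abelian and do not bubble, so each $\mathcal N_{V,k}^\Gamma$ is open and closed in $\mathcal N_V^\Gamma$. For large $V$, the restriction of $\tau_V$ to it is $e(V/V^\Gamma)$ times the Poincaré dual of the virtual cycle. By Step 3 this vanishes for $k>0$.

Restriction to $\mathcal N_V^\Gamma$ becomes injective when the Euler classes of nontrivial characters are inverted [Qu]. After this inversion, $\tau_V$ equals the push-forward from the regular part of $\mathcal N_{V,0}^\Gamma$ of its restriction divided by the normal Euler class. Integrating gives (2). ∎

## 3. Quadratic relations among Seiberg–Witten invariants

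From now on $X$ is a smooth homotopy K3 surface, with lattice $\Lambda$. Line bundles are written additively and also stand for the corresponding twists of the spin structure. Put $\chi(L)=2+L^2/2$.

We call $X$ *$\ell$-standard* if, modulo $\ell$, its Seiberg–Witten invariant is $\pm1$ at $0$ and vanishes at every other $L$ with $L^2=0$. The manifold $M$ is $\ell$-standard for every $\ell$.

Let $H=\langle h\rangle$ act on $X$, with prime order $\ell$ and with a fixed point $z$. Write $\dim P^H=2b-1$, so that $b\in\{1,2\}$. Fix an invariant metric, an invariant $\omega$ and a lift of $H$ to $S^\pm$. Let $\mathbb C_j$ be the character with Chern class $ju$. If $b=1$ we choose $u$ so that $P=\mathbb R\oplus\mathbb C_1$. For $U=\sum d_j\mathbb C_j$ put $e(U;x)=\prod(x+ju)^{d_j}$.

### 3.1. Basic classes

Give $L\in\Lambda^H$ a lift of the action and write $\operatorname{ind}(L)=\sum d_j\mathbb C_j$. The rank one configuration space is homotopy equivalent to $\mathbb{CP}^\infty$, with universal bundle $\mathbb L=L\boxtimes\mathcal O(1)$. Put $x=c_1(\mathcal O(1))$.

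The fixed components are indexed by $j\in\mathbb F_\ell$. For $r\gg0$ the virtual class of the $j$-th is $s_j[\mathbb{CP}^{d_j-b}]$ with $s_j\in\mathbb F_\ell$. We call $j$ a *basic lift* of $L$ if $s_j\neq0$, and write $B\subset\Lambda^H$ for the set of classes with a basic lift. The equivariant invariant is the following functional on $\mathbb F_\ell(u)[x]$:
$$SW_L(\phi)=\sum_j s_j\operatorname*{Res}_{x=-ju}\frac{\kappa_j\,\phi(x)}{e(\operatorname{ind}L;x)},\qquad \kappa_j=\begin{cases}u&b=1,\\ x+ju&b=2.\end{cases}$$
We use the following facts from [Ba2].

* If $L^2=0$ then $SW_L(1)$ is the ordinary invariant modulo $\ell$.
* The invariants are natural for diffeomorphisms normalizing $H$. Charge conjugation identifies those of $(L,\omega)$ and $(-L,-\omega)$ up to sign.
* If $b=2$ then $B$ is finite and $B=-B$. If $b=1$ and $d_j\ge1$, then $s_j(\omega)-s_j(-\omega)=\pm1$, with a sign independent of $L$ and $j$.
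* Equivariant connected sum with a $\overline{\mathbb{CP}}^2$ of Dirac index $-U$ replaces $SW_L(\phi)$ by $SW_L(e(U;x)\phi)$.

If $b=1$, the index theorem gives $L^2\ge-C(1+|L|)$ on $B$, where $|L|$ is a fixed norm. The a priori bound shows that $L\cdot\omega$ is bounded on one side. So $B$ tends to infinity only in directions lying in one closed half of the positive cone, which we call *forward*. Every vector in the interior of that half has finite sublevel sets on $B$.

### 3.2. The relation

Fix equivariant line bundles $W=(W_1,W_2)$ and $c\in\Lambda^H$. For $L_1,L_2\in B$ with sum $c$ put $E_i=W_i+L_i$. The *top pairs* are those maximizing $E_1^2+E_2^2$. To each we attach $\mathbb E=(W_1\otimes\mathbb L_1\otimes\mathbb C_m)\oplus(W_2\otimes\mathbb L_2)$, where $m$ is a new equivariant parameter, and
$$\rho=\pm\frac{e\big(\operatorname{ind}(\bar S^+\otimes(E_1-E_2));\,m+x_1-x_2\big)}{e(\operatorname{ind}(E_1-W_2);\,m+x_1)\;e(\operatorname{ind}(E_2-W_1);\,x_2-m)}.$$
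The sign comes from the complex orientation and depends only on the intersection numbers of the $L_i$ and $W_i$. As $m\to\infty$ we have $\rho\sim\pm m^{\deg\rho}$, where
$$\deg\rho=(L_1-L_2)^2+(W_1-W_2)(L_1-L_2)-\tfrac12(L_1^2+L_2^2).$$

A *tautological class* is a polynomial over $\mathbb F_\ell(u)$ in $m$ and the Chern classes of the $\operatorname{ind}(y\otimes\mathbb E)$ with $y\in K_H(X)$. These include the Chern classes of $\mathbb E_z$, and hence $x_1+x_2$ up to a constant depending on the pair.

**Proposition 3.1 (The quadratic relation).** *For every tautological class $\alpha$, the sum of $(SW_{L_1}\otimes SW_{L_2})(\alpha\rho)$ over the top pairs is a polynomial in $m$.*

*Proof.* For $\alpha$ of degree at most two this is Theorem 2.2 with $N=2$. To allow any degree we add summands that take no part in the relation. Choose $\theta\in\Lambda^H$ with finite sublevel sets on $B$ and a unique minimum $L_*$ there.

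We first simplify $SW_{L_*}$ by blowing up. Near a fixed point take complex coordinates with weights $(a,a')$, $a\ne0$. Then $S^\pm\otimes L_*=\Lambda^{0,*}\otimes\mathbb C_w$ for some $w$. Blowing up and pulling back $\mathbb C_w$ changes no index and no invariant, and it produces a fixed point with data $(a,a'-a,w)$. Conjugating the coordinates replaces $w$ by $w+a+a'$. So every value of $w$ can be reached.

Blowing up such a point and subtracting the exceptional curve from $L_*$ replaces $SW_{L_*}(\phi)$ by $SW_{L_*}((x+wu)\phi)$. We thus find an iterated blow-up $\hat X$ and an exceptional class $\epsilon$ for which $SW_{L_*+\epsilon}$ is a nonzero multiple of evaluation at one point. We choose the lift so that this point is $x=0$.

Take $N$ large. For $3\le i\le N$ put $W_i=-n\theta-\epsilon$ and $E_i=-n\theta+L_*$. Let $E=\bigoplus E_i$, where $E_1,E_2$ come from a top pair. Let $\Gamma=H\times(\mathbb Z/\ell)^{N-1}$, acting on $W_i$ with weight $m_i$, where $m_1=m$ and $m_2=0$.

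The class of a fixed component is a product of rank one classes. By the bound on $F_A^+$ in Lemma 2.1, these are taken in the chamber of $\omega$. If the product is nonzero, then the $\Lambda$-parts $L_i$ of the factors lie in $B$ and have a fixed sum, so there are finitely many possibilities. For $n\gg0$, the second Chern class is least exactly when $(L_1,L_2)$ is a top pair and the remaining summands are the $E_i$ above. So Theorem 2.2(2) applies.

Form $\alpha$ from $\mathbb E-\bigoplus_{i\ge3}E_i\otimes\mathbb C_{m_i}$. Each term of the localization formula is the term in the statement, with $\rho$ multiplied by factors involving $m_3,\dots,m_N$. The leading term of those factors in $m_3,\dots,m_N$ depends only on the non-equivariant class of $E_1\oplus E_2$. It is therefore the same for all top pairs. Taking leading coefficients proves the proposition. ∎

We will mostly use this by expanding at $m=\infty$, where negative powers must cancel. If there is only one top pair, and $\chi(y\otimes E_1)\not\equiv\chi(y\otimes E_2) \pmod \ell$ for some $y$, then $x_1$ and $x_2$ are both tautological. It follows that $\deg\rho\ge0$.

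A useful choice is $W=(0,-L_2)$, for a given pair with $L_1^2=L_2^2$. Then
$$\deg\rho=-L_1\cdot L_2,\quad\text{and the top pairs }(L,L')\text{ maximize }L^2+(L-L_1)^2. \tag{3.1}$$

### 3.3. The shape of $B$

Call $L$ a *vertex* if $(L,L)$ is the only top pair for $W=0$ and $c=2L$.

**Lemma 3.2.** *Every basic lift of a vertex has $d_j=b$. If $b=2$ there is only one. If $b=1$, any two differ by $\pm1$.*

*Proof.* The numerator of $\rho$ is $e(\mathbb C\oplus P_{\mathbb C};m+x_1-x_2)$. Symmetric polynomials in $y_1=m+x_1$ and $y_2=x_2$ are tautological. Using them, we can examine the pole at $m=0$ of each unordered pair of lifts separately.

For a pair $(j,j)$, normalize so that $j=0$, and put $a=d_0-b$. Inserting $(x_1+x_2)^a(y_1y_2)^a$ gives a pole of order $a$. So $a=0$.

For $i\ne j$, the class $(y_1+iu)(y_2+iu)$ kills the term $(j,i)$ and multiplies the term $(i,j)$ by $(i-j)um$. So the numerator of that term vanishes at $m=0$ to order at least $2b-1$. This forces $b=1$ and $i-j=\pm1$. ∎

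A *face* is the set of points of $B$ at which a linear function, possibly zero, attains its minimum. If $c$ is a sum of two points of a face, then all pairs with sum $c$ lie in that face.

**Proposition 3.3.** *Let $F$ be a finite face. If $b=1$, assume that its differences span a negative definite lattice. Then the convex hull of $F$ contains no vector of positive square.*

*Proof.* A *cell* is the set of points of $F$ maximizing $L^2$ plus some linear function. The convex hulls of the cells cover that of $F$. So it suffices to rule out a cell $C$ with $k=\max_{L,L'\in C}L\cdot L'>0$.

Among pairs in $C$ with product $k$, choose $(L_1,L_2)$ to maximize a generic linear function of $c=L_1+L_2$. Both are extreme points of $C$, hence vertices. For $W=0$ the top pairs $(L,L')$ are the pairs in $C$ with sum $c$, and each has product $k$. Put $n=-\frac12(L_1-L_2)^2$ and
$$s=-\tfrac12(L-L_1)^2=\tfrac12\big((k-L\cdot L_2)+(k-L_1\cdot L')\big)\ge0.$$
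Likewise $n-s=-\frac12(L-L_2)^2\ge0$. If $s=0$, then $(L,L_2)$ and $(L_1,L')$ both have product $k$, and their sums average to $c$. So $L=L_1$.

All top pairs have $\deg\rho=-n-k$. The coefficient of $m^n$ in
$$\alpha=c_n\big(\operatorname{ind}(L_1^*\otimes\mathbb E)+(n-2)\mathbb C_m\big)$$
is $\binom{n-s}{n}$, which vanishes unless $s=0$. Let $a_i$ be least with $SW_{L_i}(x^{a_i})\ne0$. Insert $\alpha\,(x_1+x_2)^{a_1+a_2}$. The coefficient of $m^{-k}$ shows that $\binom{a_1+a_2}{a_1}=0$ in $\mathbb F_\ell$. By Lemma 3.2 this leaves two possibilities, both with $b=1$:

* $\ell=3$, and some $L_i$ has three basic lifts and square $2$;
* $\ell=2$, and both $L_i$ have two basic lifts and square $0$, with $a_1=a_2=1$.

Apply this first to a cell consisting of one point $L$ of maximal square. If $L^2>0$, then $\ell=3$ and $L^2=2$. By (3.1), $(L,L)$ is the only top pair for $W=(0,-L)$, and $\deg\rho=-2$. As $\chi(L)\not\equiv\chi(0)$, this is a contradiction. So $L^2\le0$ on $F$.

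This leaves the case $\ell=2$. By (3.1), $(L_1,L_2)$ is the only top pair for $W=(0,-L_2)$, and $\deg\rho=-k$. Inserting $(x_1+x_2)c_2(\mathbb E_z)$ gives leading term a nonzero multiple of $m^{1-k}$, so $k=1$. Then $y=[L_2]-1$ makes $x_1,x_2$ tautological, a contradiction. ∎

**Lemma 3.4.** *Let $F$ be a face lying in a negative semidefinite lattice with radical $I$. Order $I$ by a linear function, and assume that $F$ has a least element in each coset of $I$ that it meets. Suppose that the least element of $F\cap I$ is $0$ and has a single basic lift. Let $2k$ be the least positive value of $-L^2$ on $F$, and assume $b=2$ or $k=1$. Then no two elements of $F$ of square $-2k$ have as their sum an element $\le0$ of $I$.*

*Proof.* Suppose $L_1,L_2$ do. We may take them least in their cosets, so that they are vertices. By (3.1), the top pairs for $W=(0,-L_2)$ are $(L_1,L_2)$, with $\deg\rho=-2k$, and possibly $(0,0)$.

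Normalize so that the basic lift of $0$ is $j=0$. The class $c_k(\operatorname{ind}(\mathbb C_m\oplus W_2)-\operatorname{ind}\mathbb E)$ kills the term $(0,0)$, and on the other term it has leading part $m^k$. If $b=2$ then $SW_{L_i}(1)\neq0$. If $k=1$ we may also insert any polynomial in $x_1,x_2$. In both cases $m^{-k}$ survives. ∎

## 4. Symplectic actions of prime order

Here we prove Theorem 1.3.

### 4.1. The fixed set

**Proposition 4.1.** *If $X$ is $\ell$-standard and $b=2$, then $B=\{0\}$, and $0$ has a single basic lift.*

*Proof.* As $B=-B$, Proposition 3.3 shows that $B$ spans a negative semidefinite lattice. Let $I$ be its radical. An extreme point $L$ of $B\cap I$ is a vertex, so $SW_L(1)\neq0$ by Lemma 3.2. Hence $L=0$, and $B\cap I=\{0\}$. If $B\ne\{0\}$, apply Lemma 3.4 to a shortest nonzero element and its negative. ∎

Now let $X=M$ and let $G=\langle g\rangle$ be symplectic of odd prime order $p$. We take $\ell=p$ and $H=G$, with its lift to the spin structure. For $W=(t,0)$ and $c=0$ the relation has one term, of degree zero. So $\rho$ is constant, which means that
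$$\operatorname{ind}\big((S^+-2)\otimes t\big)=0\quad\text{for every equivariant line bundle }t. \tag{4.1}$$
Since $\operatorname{ind}(S^+)=\mathbb C\oplus P_{\mathbb C}$, it follows that $\operatorname{ind}(0)=\mathbb C^2$.

Take $t=npL$ with $L\in\Lambda^G$, and compute the trace of $g$ in (4.1) by the fixed point formula. The part linear in $n$ is a multiple of $\sum_C\lambda_C\,L\cdot C$, summed over the fixed surfaces. Here $\lambda_C=(\zeta+\zeta^{-1}-2)/(\zeta-\zeta^{-1})\neq0$ for some primitive $p$-th root of unity $\zeta$. So $\sum\lambda_C[C]=0$, and each $C$ has square zero.

There must then be an isolated fixed point, since otherwise $g$ would have trace zero on $\operatorname{ind}(0)$. But in that case the classes $[C]$ are linearly independent [Ed, Corollary 2.6]. So the fixed set is finite.

There are $24-p\nu$ fixed points, where $\nu(p-1)=\operatorname{rk}\mathbf L_G\le19$, so there are at least three. In the exact sequence
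$$H^2_G(M;\mathbb Z)\to\bigoplus_{z\in M^G}\mathbb Z/p\to H^3(M/G,M^G;\mathbb Z)=\mathbb Z/p$$
each summand maps isomorphically. Hence the characters $t\mapsto\operatorname{tr}(g|t_z)$ are distinct, and so linearly independent. By (4.1), $G$ acts trivially on each $S^+_z$. That is, it acts on $T_zM$ through $SU(2)$, with some rotation angle $\theta_z$.

Now $2=\sum_z(2-2\cos\theta_z)^{-1}$. Averaging over the generators of $G$ gives $2=|M^G|(p+1)/12$. So $|M^G|=24/(p+1)$ and $p\le7$.

### 4.2. Excluding roots

Suppose $\mathbf L_G$ has a root. Its orbit spans an irreducible root lattice of rank $p-1$ with an automorphism of order $p$, which must be $A_{p-1}$. Since $M^G$ is finite, $\Lambda$ is a sum of regular and trivial modules [Ed, Proposition 2.4], so $\mathbf L_G=(g-1)\Lambda$.

We can therefore find $t\in\Lambda$ such that, with $t_i=g^it$, the differences $t_i-t_j$ are the roots of this $A_{p-1}$. Any root of $\mathbf L_G$ pairs integrally with all the $t_i$, so it projects into $A_{p-1}$. Consequently the roots $\delta\in\mathbf L_G$ with $t\cdot\delta\ge1$ are exactly the $t_j-t$, and for these $t\cdot\delta=1$.

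**A bundle with two splittings.** By obstruction theory on $(M/G,M^G)$, a $G$-bundle is determined by its fibres at the fixed points, its determinant and $c_2$. In particular $S^+$ is equivariantly trivial, and so $T=\operatorname{ind}(W^*\otimes\mathbb E)-\operatorname{ind}(\mathrm{End}\,\mathbb E)$.

Norms $\mathsf N y=\sum g^iy$ are equivariant line bundles with trivial fibres at the fixed points. Since $\Lambda$ has a regular summand, every multiple of $p$ is a product of two norms. Choose norms $a,a'$ with $2a\cdot a'=pt^2-(\mathsf Nt)^2$. Then
$$\textstyle(\bigoplus_it_i)\oplus a\oplus a'\;\cong\;\mathsf Nt\oplus(a+a')\oplus\mathbb C[G].$$
So the $G$-bundle $W=\bigoplus_i g^i(t\oplus a\oplus a')$, of rank $3p$, is also a sum of equivariant line bundles.

Take $E\cong W$ and $\Omega=S^2$. Let $\mathcal L=\det\operatorname{ind}(t^*\otimes\mathbb E)$, and let $\alpha$ be the Euler class of $\bigoplus_ig^{i*}\mathcal L$. We compute $I(\alpha)\in H^{2p-2}(BG)$ using two split groups $\Gamma=G\times\Gamma_0$. In both cases $\alpha$ extends to $\Gamma$. On a fixed component it equals $\Pi(c_1^{\Gamma_0}\mathcal L)$, where $\Pi(x)=x^p-u^{p-1}x$.

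By the wall-crossing formula for families [BK2], a rank one problem with invariant Dirac index $d$ and invariant $s$ has class
$$s\,[\Omega\times\mathbb{CP}^{d-2}]+\varepsilon\,[\mathrm{pt}\times\mathbb{CP}^{d-1}],$$
with a universal sign $\varepsilon$. Fixed components are fibre products over $\Omega$. So their class vanishes as soon as two factors have $s=0$.

**First splitting.** Let $\Gamma_0$ scale the equivariant line bundles independently. By Proposition 4.1, only the component on which all the $L_i$ are zero contributes. Orient $\Omega$ so that on this component every $x_i$ equals the generator $\varpi$ of $H^2(\Omega)$.

Then $T=U\otimes(\mathcal O(\varpi)-1)$, where $U=\operatorname{ind}(\mathrm{End}\,W)$. As $U$ is self-dual and $\varpi^2=0$, we get $e(T^{\rm mov})=1$. The coefficient of $\varpi$ in $c_1(\mathcal L)$ is $\chi(t^*\otimes W)\equiv1$. Thus $I(\alpha)=-su^{p-1}$, where $s=\pm1$ is the invariant of the spin structure.

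**Second splitting.** Let $\Gamma_0$ act on $g^it,\ g^ia,\ g^ia'$ with weights $iv,\ m+iv,\ m'+iv$. It commutes with $G$ up to scalars. A fixed solution is the sum of the translates of three non-equivariant solutions, for classes $L,L',L''$ with $\mathsf N(L+L'+L'')=0$.

The component where all three vanish contributes $-su^{p-1}$, as before. In any other component with nonzero class, exactly one of them is nonzero, and it is a root $\delta\in\mathbf L_G$. The condition $k\ge0$ forces it to be $L$, with $t\cdot\delta\ge1$. So $\delta=t_j-t$ for some $j\neq0$, and $k=0$.

The class of this component is $\varepsilon[\mathrm{pt}]$. Using $\chi(t_i-t_{i'})=1$ for $i\ne i'$ and $\chi(0)=2$, we find there
$$T=\mathbb C[G]\otimes(\mathbb C_{-jv}-\mathbb C),\qquad c_1(\mathcal L)=-jv.$$
So $e(T^{\rm mov})=-\Pi(-jv)/u^{p-1}$, and the component contributes $-\varepsilon u^{p-1}$. Summing over $j$ gives $I(\alpha)=(\varepsilon-s)u^{p-1}$. This contradicts the first computation and proves Theorem 1.3. ∎

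## 5. Non-symplectic actions of prime order

Now let $b=1$. Since $\chi(\delta)=1$, wall-crossing shows that for every invariant root $\delta$ one of $\pm\delta$ lies in $B$. We would like to show that such roots cannot sum to zero. The following is what we need.

**Theorem 5.1.** *Let $X$ be $\ell$-standard and let $H$ have prime order $\ell$, with $b=1$. Let $g$ be a diffeomorphism of finite order normalizing $H$. Let $\sigma=\pm g$ act on $\Lambda^H$, with the sign that preserves the forward cone. Suppose that $\sum_{i=0}^{p-1}\sigma^i\delta=0$ for a root $\delta\in\Lambda^H$ and a prime $p$. Then $p=3$, $\ell\equiv1\pmod 3$, and $\sigma$ fixes a primitive isotropic $f\in\Lambda^H$ with $f\cdot\Lambda^H\subset\ell\mathbb Z$.*

*Proof.* The group $H$ has fixed points, because $\chi(\delta)=1$. The orbit of $\delta$ spans $A_{p-1}$. Changing $\delta$, we may assume that the $\delta_i=\sigma^i\delta$ form the affine diagram in cyclic order and all lie in $B$.

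*Step 1: a supporting hyperplane.* Suppose the closed convex hull of $B$ meets the open backward cone. Let $c$ be a point of the intersection of largest square. Then $-c$ attains its minimum on a finite face whose convex hull contains $c$. This contradicts Proposition 3.3.

So some nonzero $\theta$ in the closed forward cone is nonnegative on $B$. By averaging we may take it $\sigma$-invariant. The face $F=B\cap\theta^\perp$ contains $0$ and the $\delta_i$. The lattice $\Lambda^H\cap\theta^\perp$ is negative semidefinite with radical $\mathbb Zf$, where $f$ is forward or zero. Let $L_0=-n_0f$ be the least element of $F\cap\mathbb Zf$. It is a vertex, with one or two basic lifts.

*Step 2: the case of one basic lift.* Then $SW_{L_0}(1)\ne0$, so $L_0=0$.

Let $L_1,L_2\in F$ be roots with $L_1\cdot L_2=1$. We claim that $L_1+L_2-nf\in F$ for some $n\ge0$. If not, take $L_1,L_2$ least in their cosets. By (3.1) they form the only top pair for $W=(0,-L_2)$, and $\deg\rho=-1$. Since $\chi(L_1)\not\equiv\chi(0)$, this is impossible.

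By induction $\delta_0+\dots+\delta_{p-2}-nf\in F$ for some $n\geq0$. Adding $\delta_{p-1}$ contradicts Lemma 3.4.

*Step 3: indices in the case of two basic lifts.* First let $\ell$ be odd. For $W=0$, polynomials in $x_1+x_2$ isolate each term $(j,j)$ of $(L_0,L_0)$, so its $\rho$ is constant. The multiplicities $d_i$, less the indicator function of the two basic lifts, are thus odd about each of two adjacent points. They therefore vanish, and $\operatorname{ind}(L_0)$ is the sum of two adjacent characters.

If $L_0=0$, then wall-crossing and conjugation give $s_j+s_{j+1}=\pm1$, while $s_j-s_{j+1}=\pm SW_0(1)=\pm1$. This would force $s_js_{j+1}=0$. So $n_0>0$.

Next take $W=(f,0)$. The pair $(L_0,L_0)$ is still the only top pair, and $\deg\rho=0$. Suppose $f$ has different weights at two fixed points, or nonzero degree on a fixed surface. Then the Chern classes of $\mathbb E$ at those points, or of its index over that surface, separate the four pairs of lifts. So each $\rho$ is constant. Taking traces of $h$ gives
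$$\zeta^jA+\zeta^{-i}A'=C$$
for two values of $i$ and two of $j$. Here $\zeta$ is a primitive $\ell$-th root of unity, $A$ is the trace on $\operatorname{ind}(f+L_0)$, and $A',C$ do not depend on $i,j$. Hence $A=0$. But $A\equiv2$ modulo $1-\zeta$, a contradiction.

So $f$ has a lift that is trivial on the fixed set. It follows that $f\cdot\Lambda^H\subset\ell\mathbb Z$, and that twisting by $f$ changes none of the indices attached to classes in $f^\perp$.

Now let $\ell=2$. Then $SW_{L_0}(1)=0$, so again $n_0>0$. The fixed set consists of surfaces [Br], and the signature and Lefschetz formulas give $\sum(2-2g(C)+C^2)=0$. If there are several surfaces, each is homologically essential [Ed], and each term is $\le0$ by evenness or the adjunction inequality. So every term vanishes. Therefore $h$ has trace zero on every $\operatorname{ind}(\bar S^+\otimes t)$.

Let $\gamma\in f^\perp$ be a root. By wall-crossing its coset modulo $f$ meets $F$, and the least element $\gamma'$ there has one basic lift by Lemma 3.2. For $W=(0,\gamma+nf)$ the pair $(\gamma',L_0)$ is the only top pair, and $\deg\rho=1$. For both lifts of $L_0$, $\rho$ must be a polynomial. So $|A\pm A'|=1$, where $A$ is the trace on the index of a multiple of $f$, and $A'$ is the trace on that of an element of $\gamma+\mathbb Zf$.

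Since $A$ is even, $A=0$ and $A'=\pm1$. Thus every $\operatorname{ind}(nf)$ is the regular representation, and every $\operatorname{ind}(\gamma+nf)$ is a character. By the fixed point formula its trace is affine in $n$ on each parity class, so the character depends only on the parity of $n$.

*Step 4: generating functions.* Put $\mathcal S_L=\sum_nq^nSW_{L+nf}$, and $a_\gamma=\mathcal S_\gamma(1)/u$ for roots $\gamma\in f^\perp$. Fix the overall sign so that $\mathcal S_0(1)=1$. Then $\mathcal S_0$ is the expectation $\mathbf E$ for a measure with masses $\beta$ and $1-\beta$ at two adjacent points.

By wall-crossing, $\beta$ and the $a_\gamma$ lie in $\mathbb F_\ell(q)$. Their expansions at $q=\infty$ are the series for the opposite chamber. Hence
$$\text{the polar divisor of }\beta\text{ is }n_0[0]+[1]+n_0[\infty]. \tag{5.1}$$
We claim that for roots $\gamma,\gamma'\in f^\perp$ with $\gamma\cdot\gamma'=1$,
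$$a_\gamma a_{-\gamma}=\pm\beta(1-\beta),\qquad a_\gamma a_{\gamma'}=\pm a_{\gamma+\gamma'}(\beta+c)\quad\text{for some }c\in\mathbb F_\ell. \tag{5.2}$$

We sum the relations over all totals in a coset of $\mathbb Zf$. If $E_1-E_2$, $E_1-W_2$ and $E_2-W_1$ are roots, then
$$\rho=\pm\Big(1+\frac{\xi-\eta+cu}{m}+\cdots\Big), \tag{5.3}$$
where $\xi=c_1\operatorname{ind}((W_1-W_2)\otimes\mathbb L_1)$ and $\eta=c_1\operatorname{ind}((W_2-W_1)\otimes\mathbb L_2)$. By Step 3, $c$ does not depend on the multiples of $f$. Also $\xi-x_1$ and $\eta-x_2$ are constant, except that for $\ell=2$ they may contain a term $nu$, where $n$ is the multiple of $f$ in that factor. Note that $\mathbf E(n)=0$, since $X$ is $\ell$-standard.

For the first identity take $W=(0,\gamma)$. Modulo $f$ the top pairs are $(\gamma,-\gamma)$, with $\rho\sim\pm m^{-2}$, and $(0,0)$, to which (5.3) applies. Inserting $1$ gives $\mathbf E(\xi-\eta+cu)=0$. Now insert
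$$c_1\operatorname{ind}(\gamma^*\otimes\mathbb E)-2c_1(\mathbb E_z)+m.$$
This is $m+O(1)$ on the first kind of pair, and $-\xi$ plus a constant on the second. The coefficient of $m^{-1}$ shows that $u^2a_\gamma a_{-\gamma}$ is, up to sign, the variance of $\xi$. That variance is $u^2\beta(1-\beta)$.

For odd $\ell$ this computation gives more. We have $\xi-\eta+cu=x_1-x_2$, so only the mixed pairs of lifts contribute. Inserting also a polynomial in $x_1+x_2$ shows that the convolution $\mathcal S_\gamma*\mathcal S_{-\gamma}$ is supported at one point. By Step 3 the proof of Lemma 3.2 applies to $\mathcal S_{\pm\gamma}$, so each is a measure on at most two adjacent points. Hence each is supported at one point.

For the second identity take $W=(0,-\gamma')$. Modulo $f$ the top pairs are $(\gamma,\gamma')$, with $\rho\sim\pm m^{-1}$, and $(0,\gamma+\gamma')$, to which (5.3) applies. The coefficient of $m^{-1}$ gives the identity, provided $\eta$ is constant on the support of $\mathcal S_{\gamma+\gamma'}$. For odd $\ell$ we have just seen this.

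For $\ell=2$ the only alternative is a term $nu$, which would give
$$a_\gamma a_{\gamma'}+a_{\gamma+\gamma'}(\beta+c)+q\,\tfrac{d}{dq}a_{\gamma+\gamma'}=0.$$
Each of these three terms has a double pole at $q=1$ with coefficient $1\in\mathbb F_2$, so this is impossible. This proves (5.2).

*Step 5: conclusion.* By naturality the $a_{\delta_i}$ agree up to nonzero constants. By (5.2), $a_\delta^p$ is a polynomial of degree $p$ in $\beta$ that vanishes at both $0$ and $1$. Its roots have multiplicities less than $p$. So all zeros of $\beta$ and of $1-\beta$ have multiplicity divisible by $p$, and
$$1/\beta=1+c\,\varphi^p\qquad\text{with }c\in\mathbb F_\ell^\times,\ \varphi\in\mathbb F_\ell(q).$$

By (5.1) the right side has a simple zero, so $p\ne\ell$. Its zero divisor $n_0[0]+[1]+n_0[\infty]$ is then a sum of $p$ disjoint fibres of $\varphi$, all of the same degree. This forces $p=3$ and $n_0=1$. Finally, $\varphi(0),\varphi(1),\varphi(\infty)$ are distinct elements of $\mathbb F_\ell$ with the same cube, so $\ell\equiv1\pmod3$. ∎

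## 6. Completing the proofs

### 6.1. Elements of prime power order

**Lemma 6.1.** *Let $h$ be a symplectic diffeomorphism of $2$-power order of a homotopy K3 surface, with $h\neq1$. It has a spin lift that is trivial on $S^+$ at all its fixed points. If $h$ fixes a root $\delta$, its trace on $\operatorname{ind}(\delta)$ has absolute value $1$.*

*Proof.* A symplectic involution has eight isolated fixed points [Br; FL, §3.4], so the fixed set of $h$ is finite. We use induction on the order. The square of a spin lift $\hat h$ is $\pm1$ on $S^+$ at all fixed points, with the same sign. The minus sign would give trace $0$ on $\operatorname{ind}(S^+)=\mathbb C^4$. So $\hat h=\pm1$ on each $S_z^+$.

Put $\nu_z=(2-2\cos\theta_z)^{-1}$. The trace on $\operatorname{ind}(S^+)$ gives $\sum\nu_z=2$, and the trace on $\operatorname{ind}(0)$ is $\sum\pm\nu_z$. The average of the latter over the odd powers of $\hat h$ is $d_+-d_-$, where $d_\pm$ is the multiplicity of the eigenvalue $\pm1$. These multiplicities are even by the quaternionic structure, and $d_++d_-=2$ by induction. So the average is $\pm2$, and all the signs agree.

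It follows that the traces on $\operatorname{ind}(\delta)$ have absolute value at most $2$. By induction their mean square over $\langle h\rangle$ is at most $5/2$. This mean square is a sum of squares of multiplicities, so it is an odd integer. Hence it is $1$. ∎

**Proposition 6.2.** *Let $H\subset\mathrm{Diff}(M)$ be a $2$-group preserving a root $\delta$ up to sign. Neither of the following can occur.*

1. *$H=\langle h\rangle$, $h\delta=-\delta$, and $h$ has no eigenvalue $-1$ on $P$.*
2. *$H$ fixes $\delta$, and $\bar H$ is the four-group.*

*Proof.* Let $\epsilon$ be the character of $H$ on $\delta$, and put $Q=P\otimes\epsilon$. Let $\Delta$ be the image of $H$ in $O(Q)$. In both cases $Q^\Delta=0$ and $w_3(Q)\ne0$ in $H^3(B\Delta;\mathbb F_2)$.

The lifts of $H$ to $S^\pm\otimes\delta$, antilinear where $\epsilon=-1$, form an extension $\tilde H$ of $H$ by $U(1)$. A finite-dimensional approximation of the monopole map [BF] is an $\tilde H$-map
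$$(V\oplus U)^+\to(V'\oplus U\oplus Q)^+$$
that restricts to the inclusion on $U^+$, with $V-V'=\operatorname{ind}(\delta)$.

By Lemma 6.1, on the kernel of $\tilde H\to\Delta$ this index is a one-dimensional character. Pass to the fixed points of the kernel of that character. We may then assume that $\tilde H$ is an extension of $\Delta$ by $U(1)$, still with $\dim V=\dim V'+1$.

Now $H^*(B\tilde H;\mathbb F_2)=H^*(B\Delta;\mathbb F_2)[x]$, where $x=w_2(\det V\otimes\det V'^*)$. Comparing Thom classes shows that $e(V)$ divides $e(V')w_3(Q)$. Both Euler classes are monic in $x$, and the first has larger degree. So $w_3(Q)=0$, a contradiction. ∎

**Lemma 6.3.** *Let $\ell$ be an odd prime. If $h\in\mathrm{Diff}(M)$ has $\ell$-power order and $h^\ell$ is symplectic, then $h^\ell=1$.*

*Proof.* Otherwise we may assume that $h$ has order $\ell^2$. It acts on $\mathbf L_{\langle h^\ell\rangle}$ with primitive $\ell^2$-th roots of unity. By Theorem 1.3 this lattice has rank $12$, $16$ or $18$ for $\ell=3,5,7$, so $\ell=3$.

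Having no roots, it is the Coxeter–Todd lattice, with $h^3$ acting as an Eisenstein scalar [FL, GS]. So $h$ lies in the complex reflection group with degrees $6,12,18,24,30,42$ [CS], and it has a primitive ninth root of unity as an eigenvalue of multiplicity two. That multiplicity is at most the number of degrees divisible by $9$ [Sp, Theorem 3.4], which is one. ∎

**Proposition 6.4.** *Let $g,h$ generate a finite cyclic subgroup of $\mathrm{Diff}(M)$. Suppose $g$ has $p$-power order, with $p$ an odd prime, and is not symplectic. Suppose $h$ has $\ell$-power order and acts on $P$ with prime order $\ell$. Then no $h$-invariant root satisfies $\sum_{i=0}^{p-1}g^i\delta=0$.*

*Proof.* Suppose such a root exists, and first let $\ell$ be odd. By Lemma 6.3, $H=\langle h\rangle$ has order $\ell$. By Theorem 5.1, $p=3$ and $\ell\equiv1\pmod3$. Since $gh$ rotates $P$ with order divisible by $3\ell$, we must have $\ell=7$. Moreover $(\Lambda^H)^\perp$ contains a $12$-dimensional subspace on which $g$ has no fixed vector. So $\Lambda^H$ has rank $10$ or $4$.

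In the first case $g$ fixes no nonzero element of the discriminant group of $\Lambda^H$, yet it fixes $f/7$. In the second case $f^\perp/f\cong A_2$, although the discriminant of $\Lambda^H$ is a power of $7$. Both are impossible.

For $\ell=2$ we prove the statement for every $2$-standard $X$, by induction on the order of $h$. Order two is Theorem 5.1. Otherwise the involution $\iota\in\langle h\rangle$ is symplectic. Resolve $X/\iota$ equivariantly to a homotopy K3 surface $X'$ [FL, §4.2].

The manifold $X'$ and the orbifold $X/\iota$ differ by negative definite pieces bounded by copies of $\mathbb{RP}^3$, which has positive scalar curvature. So the blow-up formula applies along these necks (compare [Ma]), and a class with odd invariant on $X'$ determines a basic lift for $\iota$. By Proposition 4.1 such a class lies in the span of the exceptional spheres. Since the spin structure has odd invariant [MS], $X'$ is $2$-standard.

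Arrange that the $\delta_i=g^i\delta$ form the affine diagram in cyclic order. By Lemma 6.1, an $\iota$-invariant root has a lift that is $-1$ at exactly two fixed points. Applying this to $\delta_i$, $\delta_i+\delta_{i+1}$ and $\delta_0+\delta_1+\delta_2$ (a root or zero) shows that the pair for $\delta_i$ is $\{z_i,z_{i+1}\}$, where the $z_i$ form a $g$-orbit of length $p$. So $h$ fixes each $z_i$.

Let $S_i\subset X'$ be the sphere over $z_i$. The bundle $\delta_i$ descends and extends over $X'$ with degree $1$ on $S_i$, degree $-1$ on $S_{i+1}$, and degree zero on the other spheres. These extensions are $h$-invariant roots, permuted by $g$, with sum zero. This contradicts the induction hypothesis. ∎

### 6.2. Proof of Theorem 1.1

We use three facts about a group $\Delta$ of automorphisms of an irreducible simply laced root system $R$ spanning a real vector space $V$.

**(a)** *If no root is orthogonal to $V^\Delta$, then $\Delta$ fixes a root.* Indeed it preserves a chamber, hence a highest root.

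**(b)** *If $V^\Delta=0$, then some element of prime order has an orbit of roots with sum zero.* If $\Delta$ meets the Weyl group nontrivially, this holds because the stabilizer of a subspace in the Weyl group is generated by reflections. Otherwise $|\Delta|$ divides $6$, and the case of prime order is clear. For $|\Delta|=6$, by (a) the subgroup of order three either has such an orbit or fixes a root. In the latter case the involutions negate that root.

**(c)** *If $\Delta$ is cyclic and acts freely on $R$, then a generator has an eigenvalue of order $|\Delta|$* [RLYG, Proposition 1].

Let $G\subset\mathrm{Diff}(M)$ be a finite group of least order such that $\bar G$ is cyclic, dihedral or tetrahedral and $\mathbf L_G$ has a root. Let $R\subset\mathbf L_G$ be a minimal nonempty invariant root system, with span $V$. Then $\mathrm{Hom}_G(P,V)=0$. By Frobenius reciprocity and the minimality of $G$, the system $R$ is irreducible. By the minimality of $R$, a normal subgroup that fixes one root of $R$ fixes them all.

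*$\bar G$ trivial.* By (b), an element $g$ of $p$-power order has a root with $\sum_{i<p}g^i\delta=0$. For $p=2$ this contradicts Proposition 6.2(1). For odd $p$ it contradicts Lemma 6.3 and Theorem 1.3.

*$\bar G$ cyclic of order $n>1$.* By minimality and (a), the kernel of $G\to\bar G$ acts trivially on $R$. So $G$ is cyclic, again by minimality. Its image $\Delta$ acts freely on $R$, and by (c) the order of $\Delta$ is a proper divisor of $n$. Hence some $h$ of $\ell$-power order is trivial on $R$ and has prime order $\ell$ on $P$.

By (b), some $g$ of $p$-power order has a root with $\sum_{i<p}g^i\delta=0$. It is not symplectic, since it acts nontrivially on $R$. There are three cases.

* If $p$ is odd, this contradicts Proposition 6.4.
* If $p=2$ and $\ell$ is odd, it contradicts Lemma 6.3 and Theorem 5.1.
* If $p=\ell=2$, then $h\in\langle g^2\rangle$, so $g$ has order at least four on $P$. This contradicts Proposition 6.2(1).

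*$\bar G$ dihedral.* Let $H$ be the preimage of a cyclic subgroup of index two, and let $\epsilon$ be the sign character of $G/H$. Then $P=\epsilon\oplus P'$, and $P'|_H$ induces to $P'\oplus P'$. So $\mathrm{Hom}_H(P',V)=0$. By minimality and (a), $H$ is trivial on $R$. As $V$ does not contain $\epsilon$, all of $G$ is trivial on $R$.

By minimality $|\bar G|=2\ell$ with $\ell$ prime. For $\ell=2$, a Sylow $2$-subgroup contradicts Proposition 6.2(2). For odd $\ell$, the Frattini argument gives an element $g$ of $2$-power order that maps to a half-turn and normalizes a Sylow $\ell$-subgroup. A minimal $g$-invariant subgroup of the latter that maps onto $\mathbb Z/\ell$ is cyclic, by Maschke's theorem applied to its Frattini quotient. By Lemma 6.3 it has order $\ell$. Theorem 5.1, with $\sigma=-g$ and $p=2$, gives a contradiction.

*$\bar G$ tetrahedral.* Let $H$ be the preimage of the four-group. Then $P|_H$ induces to $P^{\oplus3}$, so $R\subset\mathbf L_H$. This contradicts minimality. ∎

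### 6.3. Proof of Theorem 1.4

Take an elliptic K3 surface with a translation of order $p$ that cyclically permutes the components $D_0,\dots,D_{p-1}$ of a fibre of type $I_p$ [GS; FL, §4.7]. Perform a logarithmic transformation of multiplicity $p$ along a smooth fibre. Since $p$ is odd, the result is homeomorphic to $M$ [GoS, §3.3].

On the boundary $T^3$ the group acts by translations, so the action extends over the new $T^2\times D^2$. Its fixed set there is empty or a torus of square zero. So the Lefschetz and signature formulas are unchanged, and the action is still symplectic.

The fibre class is now $pf'$ with $f'$ integral and invariant. The classes $D_i-f'$ are roots that are permuted cyclically and sum to zero. They therefore lie in $\mathbf L_G$. ∎
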